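\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T^\nu}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\EE}{\mathsf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
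\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Relaxation to Equilibrium for the KdV Equation]{Relaxation to Equilibrium for the KdV Equation with Quasi-Periodic Initial Data of Arbitrary Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the KdV equation on the line with analytic quasi-periodic initial data. The frequency vector is Diophantine, and the data may be arbitrarily large. We prove that if the Fourier coefficients are chosen at random, with densities, then the statistics of the solution converge as $t\to\infty$ to an explicit equilibrium state, which depends only on the density of states of the initial Schr\"odinger operator. The logarithmic time averages of an individual solution converge in probability to the same state. If the Lyapunov exponent is positive on a set of positive density of states, then the equilibrium has a continuous component in its power spectrum, and the solution is not almost periodic in time.
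\end{abstract}

\maketitle

\section{The Main Results}

After the substitution $u=-6q$, the Korteweg--de Vries equation $\partial_tu+\partial_x^3u+u\partial_xu=0$ reads
\begin{equation}\label{kdv}
\partial_tq=-\partial_x^3q+6q\partial_xq .
\end{equation}
Lax \cite{Lax} showed that the operators $H=-\partial_x^2+q(t,\cdot)$ at different times are unitarily equivalent. For periodic data this leads to a complete picture: the solution winds around a torus of isospectral potentials and is almost periodic in time \cite{McKT}. Deift \cite{De} asked what becomes of this picture for almost periodic data, and conjectured that almost periodicity in time survives.

Damanik and Goldstein \cite{DG} constructed global solutions for small analytic quasi-periodic data with Diophantine frequencies. Binder, Damanik, Goldstein and Luki\'c \cite{BDGL} proved the conjecture for these data. Their method, like that of \cite{EVY}, requires absolutely continuous spectrum. In full generality the conjecture is false: Chapouto, Killip and Vi\c san \cite{CKV} gave a counterexample of low regularity, and Zhang \cite{Zh} gave smooth limit-periodic ones. Existence is no longer an obstacle. Kotani \cite{Ko2} constructed solutions for smooth ergodic data, and Wang \cite{Wa} proved global well-posedness for all data with bounded derivatives.

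None of these results says how a solution with \emph{large} quasi-periodic data behaves as $t\to\infty$. For such data the Lyapunov exponent can be positive at low energies \cite{FSW,SS,Bj}, and then the isospectral torus of \cite{BDGL} is not available. The physics literature on integrable turbulence and soliton gases makes a general prediction. An extended integrable system should forget everything about its initial state except the conserved densities, and approach a statistical equilibrium called a generalized Gibbs ensemble; see \cite{Za,El,Sp,BDE}. Rigorous work on the dynamics of such ensembles, for example \cite{KMV} for KdV and \cite{Ag} for the Toda lattice, has started from equilibrium. \textit{In this paper we prove the prediction for typical quasi-periodic data of any size.}

\medskip

Fix $B,\kappa>0$ and a vector $\omega\in\R^\nu$ with $|n\omega|\ge a_0|n|^{-b_0}$ for $n\in\mathbb Z^\nu\setminus\{0\}$, where $a_0,b_0>0$. Let $\cD$ be the set of real functions
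\[
V(\theta)=\sum_{n\in\mathbb Z^\nu}c(n)e^{in\theta},\qquad |c(n)|\le B\exp(-\kappa|n|).
\]
We do not assume that $B$ is small. The solution $q(t,x)=\sum_nc(t,n)e^{ixn\omega}$ with $q(0,x)=V(\omega x)$ is global, and each of its derivatives is bounded uniformly in $t$, $x$ and $V\in\cD$ (Lemma~\ref{l:bounds}). Its \emph{statistics at time $t$} are described by the probability measure $\mu^V_t$ on $C^\infty(\R)$ given by
\[
\mu_t^V[F]=\lim_{A\to\infty}\frac1{2A}\int_{-A}^AF\big(q(t,x+\cdot)\big)\,dx .
\]
Here $F$ is any continuous function on $C^\infty(\R)$, such as $F(q)=q(x_1)\cdots q(x_m)$.

We call a probability measure $\PP$ on $\cD$ \emph{diffuse} if, for each $n\ne0$, the conditional law of $c(n)$ given all $c(m)$, $m\neq\pm n$, has a density in the plane. For example, the coefficients may be independent and uniformly distributed in their discs, subject to $c(-n)=\overline{c(n)}$. They may also be arbitrarily small random perturbations of the coefficients of a given potential.

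\begin{thma}
Let $\PP$ be diffuse. For $\PP$-almost every $V$ there is a probability measure $\mu_\infty^V$ on $C^\infty(\R)$, which depends only on the density of states of $-\partial_x^2+V(\omega x)$, such that the following statements hold for every continuous $F$.

$(1)$ For every $\chi\in L^1(\PP)$,
\[
\lim_{t\to\infty}\int\chi(V)\,\mu_t^V[F]\,d\PP(V)=\int\chi(V)\,\mu_\infty^V[F]\,d\PP(V).
\]

$(2)$ In the norm of $L^2(\PP)$,
\[
\lim_{T\to\infty}\frac1{\log T}\int_1^T\mu_t^V[F]\,\frac{dt}t=\mu_\infty^V[F].
\]
In particular, there is a sequence $T_j\to\infty$ along which this limit holds for almost every $V$ and all $F$.
\end{thma}

To describe the limit we need some notation. Let $\psi_\pm$ be the solutions of $H\psi=z\psi$ that decay at $\pm\infty$, and put $m_\pm(z)=\mp\psi_\pm'/\psi_\pm$. The diagonal Green function is $G_z=1/(m_++m_-)$. When a function of $x$ is regarded as a function of the potential, we evaluate it at $x=0$. The spectral measures $\sigma_\pm$ of the two half-line Dirichlet operators are given by
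\begin{equation}\label{sigma}
\frac{m_\pm(z)-m_\pm(\zeta)}{\zeta-z}=\int\frac{d\sigma_\pm(E)}{(E-z)(E-\zeta)} .
\end{equation}
The function $z\mapsto G_z$ determines $\sigma=\sigma_++\sigma_-$. By the Borg--Marchenko theorem, the pair $(\sigma_+,\sigma_-)$ determines $q$. We write $\rho$ for the density of states measure and $L$ for the Lyapunov exponent, which is determined by $\rho$.

\begin{thmb}
Let $\mu=\mu^V_\infty$ be as in Theorem~A.

$(1)$ For sufficiently negative $\zeta$, the equation
\begin{equation}\label{ndr}
L(E)v(E)-\int\log|E-E'|\,v(E')\,d\rho(E')=\frac1{E-\zeta}\qquad(\rho\text{-a.e.})
\end{equation}
has exactly one solution $v_\zeta\in L^2((1+|E|)\rho)$ with $\int v_\zeta\,d\rho=0$. Put
\begin{equation}\label{K}
\mathsf K(\zeta,z)=\frac1{\zeta-z}-\int\log(E-z)\,v_\zeta(E)\,d\rho(E).
\end{equation}
Then, for distinct and sufficiently negative $\zeta_1,\dots,\zeta_n,z_1,\dots,z_n$,
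\begin{equation}\label{det}
\mu\Big[\prod_{j=1}^n\frac{G_{\zeta_j}}{G_{z_j}}\Big]=\frac{\det\big(\mathsf K(\zeta_i,z_j)\big)}{\det\big((\zeta_i-z_j)^{-1}\big)} .
\end{equation}
Conditionally on $G$, the continuous part of $\sigma$ is split equally between $\sigma_+$ and $\sigma_-$, and each atom is assigned to one of them by an independent fair coin. These properties determine $\mu$.

$(2)$ For $\mu$-almost every $q$, the spectral measure of $H$ is pure point on $\{E:L(E)>0\}$. If $\rho\{L>0\}>0$, then the power spectrum $S$, defined by $\mu[q(0)q(x)]=\int e^{i\xi x}dS(\xi)$, has a non-zero continuous component.
\end{thmb}

At every finite time the power spectrum is carried by the countable set $\{n\omega\}$. In the situation of part $(2)$, the flow therefore produces disorder from data that have perfect long-range order. This has a consequence for individual solutions.

\begin{corc}
For $\PP$-almost every $V$ with $\rho\{L>0\}>0$, there is $\delta>0$ such that
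\[
\limsup_{t\to\infty}\sum_{|n|>N}|c(t,n)|^2\ge\delta\qquad\text{for every }N.
\]
In particular, $t\mapsto q(t,\cdot)\in L^\infty(\R)$ is not almost periodic.
\end{corc}

\begin{remark}
$(1)$ Positivity of $L$ at the bottom of the spectrum is known for $\lambda(\cos\theta_1+\cos\theta_2)$ with $\lambda$ large, and for many other large potentials \cite{FSW,SS,Bj}. Since $L$ is continuous in the energy and the potential \cite{DK}, this gives open sets of data with $\rho\{L>0\}>0$.

$(2)$ Some averaging in Theorem~A is to be expected, because for small data $\mu^V_t[F]$ is almost periodic in $t$. We obtain no rate of convergence and no statement about a prescribed datum. We do not know whether the logarithmic average can be replaced by the ordinary one.
\end{remark}

The model for the proof is phase mixing in a finite-dimensional integrable system. Changing the actions by $1/t$ produces at time $t$ a displacement of order one along the torus. If the frequency map is non-degenerate, every such displacement can be produced, and so an absolutely continuous ensemble becomes invariant under all the commuting flows. Here we have neither tori nor action variables. What replaces them is an identity for the linearized equation (Corollary~\ref{c:formula}), which expresses its secular growth through a non-negative quadratic form. We compute this form in Lemma~\ref{l:twist} and prove its non-degeneracy in Lemma~\ref{l:nondeg}. These steps lead to Proposition~\ref{p:main}, the main result of Section~\ref{sec2}. They use no information about localization or mobility edges. In the remainder of Section~\ref{sec2} we identify the measures that are invariant under the commuting flows. The theorems are proved in Section~\ref{sec3}.

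Several ingredients come from earlier work. The commuting flows are those of Killip and Vi\c san \cite{KV}. The a priori bounds combine the theorem of Dinaburg and Sinai \cite{DS} with Kotani theory \cite{Ko1} and Craig's trace formula argument \cite{Cr}. Equation \eqref{ndr} is a version of El's nonlinear dispersion relation \cite{El}, whose potential theory was studied in \cite{KT}. Formula \eqref{det} has relatives in finite-gap averaging \cite{FFM} and in random matrix theory \cite{BOS}. Its proof, and that of Lemma~\ref{l:twist}, use the compensated compactness of Murat and Tartar \cite{Ta}. For the sign of the twist in the periodic problem, see \cite{KMMT}. For relaxation by shearing in systems of free particles, see \cite{Ka}.

\section{Preliminary Lemmas}\label{sec2}

The substitution $q(t,x)\mapsto q(t,x+6at)+a$ preserves \eqref{kdv} and shifts the energy by $a$. We add a constant to all the data and \textbf{assume from now on that $H\ge1$}. ``Sufficiently negative'' then means negative. We identify quasi-periodic functions with functions on $\T$, where the $x$-derivative becomes $\partial=\omega\cdot\nabla_\theta$. We also denote it by a prime. We write $\M$ and $\Cov$ for the mean and the covariance on $\T$, and $\partial^{-1}g$ for the mean-zero primitive of $g-\M g$. By the Diophantine condition, $\partial^{-1}$ is continuous on $C^\infty(\T)$. Finally, $R_z(E)=(E-z)^{-1}$ and $\rho(b)=\int b\,d\rho$, and we identify a function $b(E)$ with the integral kernel of $b(H)$.

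\subsection{Weyl solutions and a priori bounds}
We first collect standard facts; see \cite{JM,Ko1,KV}. Let $q$ range over a set of potentials with $H\ge1$ on which every derivative is uniformly bounded, and let $z\notin[1,\infty)$. Normalize $\psi_-'\psi_+-\psi_-\psi_+'=1$. Then $R_z(x,y)=\psi_-(x)\psi_+(y)$ for $x\le y$, and this kernel decays exponentially. Put
\[
f_z=1/G_z,\qquad\Psi_z=\log(\psi_-/\psi_+),\qquad\cL_z=-\partial^3+4(q-z)\partial+2q' .
\]
The functions $m_\pm,G_z,f_z$ and their derivatives are bounded, locally uniformly in $z$. The operator $\cL_z$ is skew-symmetric, and
\begin{equation}\label{lenard}
\cL_zG_\zeta=4(\zeta-z)G_\zeta',\qquad 2G_zG_z''-(G_z')^2-4(q-z)G_z^2=-1 .
\end{equation}
As $z\to\infty$ \emph{in sectors}, that is, with $|\arg z|$ bounded away from zero,
\begin{equation}\label{exp}
f_z=2\sqrt{-z}+q/\sqrt{-z}+O(|z|^{-3/2}).
\end{equation}

For a translation invariant probability measure $\mu$ on such a set, define $\rho$ and $L$ by $\rho(R_z)=\mu[G_z]$ and $L(z)=\re\mu[m_\pm(z)]$. The function $L$ extends subharmonically to $\C$, with $\Delta L=2\pi\rho$ and $0\le L\le\re\sqrt{-z}+C$. Jensen's formula gives
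\begin{equation}\label{logb}
\sup_{E\ge1}\int\log^+\frac1{|E-E'|}\,d\rho(E')\le C .
\end{equation}
Let $z=E+i\eta$, $\eta>0$. We have $\mu[1/|\im m_\pm|]=2L/\eta$ and $\mu[\im G_z]=\partial_\eta L$. Since $4|G_z|^2/\im G_z\le1/|\im m_+|+1/|\im m_-|$, we obtain Kotani's inequality
\begin{equation}\label{kotani}
\mu\big[|\re G_z|\big]^2\le\partial_\eta L\,\big(L/\eta-\partial_\eta L\big).
\end{equation}
For almost every $E$ with $L(E)=0$, the quantities $\partial_\eta L$ and $L/\eta$ have the same finite limit as $\eta\to0$, so the right-hand side tends to zero.

Besides KdV we use the flows of the vector fields $X_\zeta q=2G_\zeta'$, $\zeta<0$. Put $a=2q+4z$ for KdV and $a=G_\zeta/(\zeta-z)$ for $X_\zeta$. In both cases the flow is $\partial_sq=\frac12\cL_za$, and
\begin{equation}\label{lax}
\partial_s\psi_\pm=a\psi_\pm'-\tfrac12a'\psi_\pm,\quad\partial_sG_z=aG_z'-a'G_z,\quad\partial_x\Psi_z=f_z,\quad\partial_s\Psi_z=af_z .
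\end{equation}
In particular $L$ is conserved. By \eqref{lax}, both $X_{\zeta_1}G_{\zeta_2}$ and $X_{\zeta_1}X_{\zeta_2}\Psi_z$ are symmetric in $\zeta_1,\zeta_2$. So the flows $X_\zeta$ commute, and $\Psi_z$ is well defined as a function of their times.

Write the first equation in \eqref{lax} as $\partial_s\vec\psi=\mathbb B(z)\vec\psi$, where $\vec\psi=(\psi,\psi')^T$, and put
\[
\cW=\det(\partial_z\vec\psi_-,\vec\psi_+)=-\tfrac12\partial_z\Psi_z-\tfrac12\partial_z\log G_z-G_z\partial_zm_- .
\]
Then $\partial_x\cW=G_z$ and $\partial_s\cW=\det((\partial_z\mathbb B)\vec\psi_-,\vec\psi_+)$. Evaluating this determinant for the two flows gives
\begin{equation}\label{flux}
\partial_t\cW=2G_z''-6qG_z+12zG_z,\qquad X_\zeta\cW=-J(z,\zeta)-\tfrac12(\zeta-z)^{-2},
\end{equation}
where
\[
J(z,\zeta)=G_zG_\zeta\prod_\pm\frac{m_\pm(z)-m_\pm(\zeta)}{\zeta-z}=\iint_{y<x<y'}R_z(y,y')R_\zeta(y,y')\,dy\,dy' .
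\]

Let $\cQ$ be the set of real functions in $C^\infty(\T)$ whose Lyapunov exponent is that of some element of $\cD$. Let $\cX$ be the closure in $C^\infty(\R)$ of $\{V(\theta+\omega\,\cdot):V\in\cQ,\ \theta\in\T\}$.

\begin{lemma}\label{l:bounds}
$(1)$ For each $j$, $\sup_{V\in\cQ}\|\partial^jV\|_\infty<\infty$. Hence $\cX$ is compact.

$(2)$ The KdV flow and the flows $X_\zeta$ are global on $\cQ$ and depend smoothly on the data. The flows $X_\zeta$ extend continuously to $\cX$.
\end{lemma}

\begin{proof}
$(1)$ We use the high-energy theorem of Dinaburg and Sinai \cite{DS} (see also \cite{Ru,MP}), which does not require small potentials. For $V\in\cD$, the equation $H\psi=E\psi$ has two bounded Floquet solutions for all $E$ outside an exceptional set. The measure of the part of this set in $[A,\infty)$ decays faster than any power of $A$, with constants that depend only on $\omega,B,\kappa$. Thus $\int_{\{E>0:L(E)>0\}}E^j\,dE\le C_j$ on $\cD$, and hence on $\cQ$.

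For $V\in\cQ$ put $\xi(E)=\frac1\pi\arg G_{E+i0}$. Then
\[
\log\big(2\sqrt{-z}\,G_z\big)=\int_0^\infty\frac{\xi(E)-\frac12}{E-z}\,dE .
\]
By \eqref{kotani}, for almost every $\theta$ we have $\xi=\frac12$ almost everywhere on $\{L=0\}$. So every coefficient in the expansion of the left-hand side as $z\to-\infty$ is bounded on $\cQ$. The coefficient of $z^{-j-1}$ is a non-zero multiple of $\partial^{2j}V$, plus a polynomial in derivatives of order at most $2j-2$. The claim follows by induction, with interpolation for the odd derivatives.

$(2)$ The map $V\mapsto G_\zeta'$ is analytic in $C(\T)$ and commutes with the translations of $\T$. Its local flow therefore preserves smoothness. It preserves $\cQ$, so it is global by $(1)$. By the resolvent identity, $X_\zeta$ is Lipschitz on $\cX$ in the norm $\sup_xe^{-\ve|x|}|q(x)|$ for small $\ve>0$. This gives the extension.

For KdV, global existence is contained in \cite[Theorem~1.5]{Wa}. It also follows from $(1)$. The energy method gives local solutions in $C^\infty(\T)$, which depend smoothly on the data and persist while $\nabla_\theta q$ is bounded. Along each line, $g=\partial_{\theta_j}q$ and its first four $x$-derivatives solve a system $\partial_t\vec g=-\vec g\,'''+6q\vec g\,'+\mathbb A\vec g$, whose coefficients have bounded $x$-derivatives by $(1)$. By the usual weighted energy estimate, the adjoint system propagates the space $H^2\cap L^2(x^2dx)\subset L^1$. This space contains $(1-\partial_x^2)^{-2}\delta_0$. By duality, $g$ is bounded on finite time intervals.
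\end{proof}

\subsection{Growth rates}
We need two facts from potential theory. For the first, see \cite{BT,BP}. The second is the Phragm\'en--Lindel\"of principle.

\smallskip
(P1) If $w$ is a difference of locally bounded subharmonic functions, then the measure $\Delta|w|$ equals $\sgn(w)\Delta w$ on $\{w\ne0\}$ and is non-negative on $\{w=0\}$.

(P2) A non-negative subharmonic function on $\C$ that has polynomial growth and tends to zero in sectors vanishes identically.

\begin{lemma}\label{l:rate}
Let $q_n(s,x)$ be solutions, with values in $\cX$, of either KdV or a fixed flow $X_\zeta$. Let $t_n\to\infty$, and normalize $\psi_-(0,0)=1$. Assume that for all non-real $z$ and all real $y$,
\[
t_n^{-1}\log|\psi_-(0,yt_n)|\to yL(z),\qquad t_n^{-1}\log|\psi_-(t_n,0)|\to u(z),
\]
where $L$ is the Lyapunov exponent of a translation invariant measure on $\cX$. Then, locally in $\{\re z>0\}$, $u$ is a difference of bounded subharmonic functions, $|u|\le CL$, and $\Delta u=2\pi v\rho$ with $|v|\le C$. Moreover, $Lv=u$ holds $\rho$-almost everywhere.
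\end{lemma}

\begin{proof}
Put $Y(s,x)=\int_{-\infty}^x|\psi_-|^2=-\im(\overline{\psi_-}\psi_-')/\im z$. Since $\mathbb B(z)$ is real and traceless for real $z$, we have
\[
|\partial_sY(x)|\le C|\vec\psi_-(x)|^2\le C\big(Y(x)-Y(x-1)\big).
\]
The constant is locally uniform in $z$, up to the real axis. Therefore $|\partial_s\log Y(x)|\le C(\log Y(x)-\log Y(x-1))$. As $\log Y$ is increasing in $x$, the convolution $\ell=\frac12e^{-|x|}*\log Y$ obeys $|\partial_s\ell|\le C\partial_x\ell$. Hence $\ell(0,-Ct_n)\le\ell(t_n,0)\le\ell(0,Ct_n)$. For fixed $z$ we have $\ell=2\log|\psi_-|+O(1)$, and so $|u|\le CL$.

Consider the transfer matrix from $(0,yt_n)$ to $(t_n,0)$. The logarithm of its norm, divided by $t_n$, is subharmonic and locally bounded in $z$. Off the real axis it converges to $|u-yL|$. Thus $\Delta|u-yL|\ge0$ for all $y$. Taking $y=\pm C$ shows that $CL\pm u$ extend subharmonically, and that $|\Delta u|\le C\Delta L$. By (P1), $v\ge y$ on $\{u>yL\}$ and $v\le y$ on $\{u<yL\}$, up to $\rho$-null sets. Let $y$ run through the rationals. We get $Lv=u$ where $L>0$. Where $L=0$, both sides vanish.
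\end{proof}

\begin{lemma}\label{l:selfav}
Let $V\in\cD$ and $z<0$. Along the KdV solution, the sup norms of $\partial^{-1}f_z$ and $\partial^{-1}G_z$ are $o(t)$. They are $O(1+t)$ uniformly in $V$. There is a bounded function $p(E)$, independent of $z$, such that
\[
\lim_{t\to\infty}\frac1t\int_0^t\M[qG_z]\,ds=\rho(pR_z).
\]
\end{lemma}

\begin{proof}
The functions $z\mapsto t^{-1}\int_0^t(q+2z)f_z(s,\theta)\,ds$ form a normal family on $\C\setminus[1,\infty)$. By \eqref{exp} they equal $-4(-z)^{3/2}+o(1)$ in sectors, uniformly in $t$ and $\theta$. Let $u,\tilde u$ be the real parts of two limit functions as $t\to\infty$, with $\theta$ allowed to vary. By unique ergodicity of the linear flow on $\T$, Lemma~\ref{l:rate} applies to both. Where $u\neq\tilde u$ we have $L>0$, and $\Delta(u-\tilde u)$ has the sign of $u-\tilde u$. So $|u-\tilde u|$ is subharmonic by (P1). It is $O(1+|z|^2)$, as is $\mathbb B(z)$. By (P2), $u=\tilde u$.

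The limit functions are real for $z<0$, so they coincide. Thus the time averages of $\partial_t\Psi_z$ converge to a limit independent of $\theta$, uniformly in $\theta$ and locally uniformly in $z$. Differentiating in $z$ gives the same for $\partial_t\cW$. The bounds follow, because $\partial_t\partial^{-1}f_z$ and $\partial_t\partial^{-1}G_z$ are the mean-zero parts of $\partial_t\Psi_z$ and $\partial_t\cW$. By \eqref{flux}, the time averages of $\M[qG_z]$ converge. They are Stieltjes transforms of measures dominated by $C\rho$, so their limit has the stated form.
\end{proof}

\subsection{The linearized flow}
Fix a KdV solution with data in $\cD$. A \emph{kernel} is a function $K(x,y)$ that depends only on $\theta+\omega\frac{x+y}2$ and $r=y-x$. We regard it as a function on $\T\times\R$, where $\partial_x=\frac12\partial-\partial_r$ and $\partial_y=\frac12\partial+\partial_r$. Even and odd refer to the variable $r$. The diagonal of $K$ is $\phi_K=K|_{r=0}$. The operators $H_x$ and $H_y$ are self-adjoint on $L^2(\T\times\R)$ and commute. With the Lax operator $P=-4\partial_x^3+6q\partial_x+3q'$, put
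\begin{align*}
\cH&=\tfrac12(H_x+H_y)=-\tfrac14\partial^2-\partial_r^2+\tfrac12(q(x)+q(y)),\\
\Box&=H_x-H_y=2\partial\partial_r+q(x)-q(y),\\
D&=\partial_t-P_x-P_y\\
&=\partial_t+\partial^3+12\partial\partial_r^2-3\partial\circ(q(x)+q(y))-6(q(y)-q(x))\partial_r .
\end{align*}
These three operators commute. Let $\cK^m$ be the space with norm $\|K\|_m=\|\cH^{m/2}K\|_{L^2}$. By Lemma~\ref{l:bounds}, this norm is equivalent to the Sobolev norm built from $\partial$ and $\partial_r$, uniformly in $t$ and $V$. In particular,
\begin{equation}\label{trace}
\|\phi_K\|_{L^2(\T)}\le C\|K\|_{3/4}.
\end{equation}
For a function $b$ of $H$ we have $\|b\|_m^2=\rho(E^m|b|^2)$. So $R_z\in\cK^1$, and the identity $\mathrm{Id}=\delta(r)$ lies in $\cK^{-1}$.

We call a solution of $DK=0$ on $\T\times\R$ \emph{transported}, and identify it with its value at $t=0$. It is obtained from that value by conjugation with the unitary propagator of $P$. Transport preserves parity, the norms $\|K\|_m$ and the mean $\M\phi_K$. Functions of $H$ are transported.

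A \emph{half-kernel} is a function $W$ on $\T\times[0,\infty)$ whose derivatives in $\partial,\partial_r$ are square integrable up to a sufficiently high order. \textbf{We always identify $\Box W$ with its even extension}, which lies in $\cK^1$. We write $\la K,K'\ra=\M\int_0^\infty KK'\,dr$. For even kernels this is half of the $L^2$ pairing, and we extend it to $\cK^1\times\cK^{-1}$.

\begin{lemma}\label{l:green}
Let $W,\widetilde W$ be half-kernels.

$(1)$ $\la W,\Box\widetilde W\ra-\la\Box W,\widetilde W\ra=2\M[\phi_{\widetilde W}\,\partial\phi_W]$.

$(2)$ If $Y\in\cK^1$ is even and $\Box Y=0$, then $\la\Box W,\cH Y\ra=-\frac12\M[\phi_Y\,\cL_0\phi_W]$.

$(3)$ If $DW=0$ for $r>0$, and $\Lambda\in\cK^1$ is even and transported, then
\[
\frac d{dt}\la W,\Lambda\ra=6\,\M[\phi_{\Box W}\,\phi_\Lambda].
\]
\end{lemma}

\begin{proof}
$(1)$ The left-hand side equals $-2\M\int_0^\infty\partial_r(\widetilde W\partial W)\,dr$.

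In $(2)$ and $(3)$ we may assume that $Y$ and $\Lambda$ lie in every $\cK^m$, by applying spectral cutoffs in $\cH$. Then $\partial_rY$ and $\partial_r\Lambda$ vanish at $r=0$.

$(2)$ Put $h=\phi_W$ and $w_2=\partial_r^2W|_{r=0}$. Then
\begin{equation}\label{bdry}
\partial_r\Box W|_{r=0}=2w_2'-q'h,\qquad\phi_{\cH W}=-w_2-\tfrac14h''+qh .
\end{equation}
Integration by parts and $(1)$ give
\[
\la\Box W,\cH Y\ra=\la\Box\cH W,Y\ra-\M[\phi_Y(2w_2'-q'h)]=-\M[\phi_Y(2\partial\phi_{\cH W}+2w_2'-q'h)].
\]
By \eqref{bdry}, the last bracket is $\frac12\cL_0h$.

$(3)$ The operator $P_x+P_y$ is formally skew-symmetric. Since $q(y)-q(x)$ vanishes at $r=0$, only the term $-12\partial\partial_r^2$ produces a boundary contribution. It equals $12\M[\Lambda\,\partial\partial_rW-\partial W\,\partial_r\Lambda]$ at $r=0$. It remains to note that $\phi_{\Box W}=2\partial\partial_rW|_{r=0}$.
\end{proof}

Given $h_0\in C^\infty(\T)$, let $h$ solve
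\begin{equation}\label{adj}
\partial_th=-h'''+6qh'+6\M[q'h],\qquad h(0)=h_0 .
\end{equation}
This equation is well-posed in $C^\infty(\T)$ in both time directions. The function $h'(t)$ solves the linearized KdV equation, so it is the derivative of $q(t)$ with respect to $V$ in the direction $h_0'$. The next lemma extends $h$ off the diagonal.

\begin{lemma}\label{l:W}
There is a half-kernel $W_h(t)$ such that $DW_h=0$ for $r>0$, $\phi_{W_h}=h$, and $\Gamma_h=\Box W_h$ is transported. For fixed $h_0$, $W_h(0)$ depends continuously on $V\in\cD$.
\end{lemma}

\begin{proof}
Fix a large $N$. Let $W^{(1)}$ be $\sum_{j\le N}w_{2j}(t,\theta)r^{2j}/(2j)!$, multiplied by a smooth cutoff in $r$, with $w_0=h$. Near $r=0$ the function $DW^{(1)}$ is even. For even $k<2N$, its $k$-th derivative at $r=0$ is
\[
12w_{k+2}'+\partial_tw_k+w_k'''-6(qw_k)'-6kq'w_k+(\text{terms in }w_0,\dots,w_{k-2}).
\]
By \eqref{adj}, this vanishes for $k=0$ if $2w_2'=q'h-\M[q'h]$. For $k\ge2$, adding a function $c(t)$ to $w_k$ does not affect the previous equations, and changes the mean of the expression by $\partial_tc$. Choose $c$, with $c(0)=0$, so that the mean vanishes, and then solve for $w_{k+2}$. In this way $DW^{(1)}=O(r^{2N})$, and the odd extension of $DW^{(1)}$ from $r>0$ lies in $\cK^{2N}$. Duhamel's formula gives an odd $W^{(2)}\in\cK^{2N}$ with $W^{(2)}(0)=0$ and $DW^{(2)}=-DW^{(1)}$ for $r>0$. Put $W_h=W^{(1)}+W^{(2)}$.

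We have $D\Gamma_h=0$ for $r>0$. By \eqref{bdry}, $\partial_r\Gamma_h|_{r=0}=-\M[q'h]$ does not depend on $\theta$, so $\phi_{\Box\Gamma_h}=0$. By Lemma~\ref{l:green}$(3)$, $\la\Gamma_h,\Lambda\ra$ is constant in time for every even transported $\Lambda$. Hence $\Gamma_h$ is transported.
\end{proof}

For $\beta\in C^\infty(\T)$ put $|\beta|_*=\sum_{j=1}^3\|\partial^j\beta\|_\infty$. This seminorm does not control $\|\beta\|_\infty$.

\begin{corollary}\label{c:formula}
Let $t>0$, $z<0$ and $g=\beta G_z(t)$, with $\beta$ real. There is an even transported kernel $\Lambda$, linear in $\beta$, with $\|\Lambda\|_1\le C|\beta|_*$ and $\M\phi_\Lambda=0$, such that
\begin{equation}\label{key}
\M[g\,h'(t)]=3\int_0^t\M[\phi_{\Gamma_h}\phi_\Lambda]\,ds+O\big(|\beta|_*+\|\beta\|_\infty\big).
\end{equation}
The constants depend on $z$ and $h_0$, but not on $t$ or $V$. Moreover, $\|\cL_zg\|_\infty\le C|\beta|_*$, and for $\zeta\notin[1,\infty)$,
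\begin{equation}\label{pair}
\la R_\zeta,\Lambda\ra=2\M[g\,G_\zeta'(t)],\qquad2(\zeta-z)\la R_\zeta,\Lambda\ra=-\M[G_\zeta(t)\,\cL_zg].
\end{equation}
\end{corollary}

\begin{proof}
At time $t$ put $\widetilde W=\beta(x)R_z(x,y)$ for $y\ge x$. Then $\phi_{\widetilde W}=g$ and $\Box\widetilde W=-\beta''(x)R_z-2\beta'(x)\partial_xR_z$. Let $\Lambda$ be the transported kernel that equals $\Box\widetilde W$ at time $t$. At that time its diagonal is a $\partial$-derivative, so $\M\phi_\Lambda=0$. By Lemma~\ref{l:green}$(1)$,
\[
2\M[gh'(t)]=\la W_h(t),\Lambda(t)\ra-\la\Gamma_h(t),\widetilde W\ra .
\]
The norm of $\Gamma_h$ is conserved, so the last term is $O(\|\beta\|_\infty)$. Lemma~\ref{l:green}$(3)$ now gives \eqref{key}. The bound on $\cL_zg$ holds because $\cL_zG_z=0$. Finally, \eqref{pair} follows from Lemma~\ref{l:green}$(1)$ with $W=R_\zeta$, and from \eqref{lenard}.
\end{proof}

\begin{remark}
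The integral in \eqref{key} is a non-negative symmetric form in $\Gamma_h$ and $\Lambda$. Its time average plays the role of the Hessian of the Hamiltonian in action variables, and our next goal is to compute it. The kernel $\Lambda$ depends on $t$ in a way we do not control, so the computation has to be uniform in $\Lambda$.
\end{remark}

For even $\Lambda\in\cK^1$, let $\pi\Lambda\in L^2(E\rho)$ be its orthogonal projection onto the functions of $H$. Thus $\rho(b\,\pi\Lambda)=\M\phi_{b(H)\Lambda}=2\la b,\Lambda\ra$. With $p$ from Lemma~\ref{l:selfav}, put
\begin{equation}\label{T}
\cT_z(\lambda)=\tfrac12\big(\rho(pR_z)\,\rho(R_z\lambda)-\rho(R_z)\,\rho(pR_z\lambda)\big).
\end{equation}

\begin{lemma}\label{l:twist}
Fix $V\in\cD$ and $z<0$. Uniformly over even transported $\Lambda$ with $\|\Lambda\|_1\le1$,
\[
\lim_{t\to\infty}\frac1t\int_0^t\Cov(G_z,\phi_\Lambda)\,ds=\cT_z(\pi\Lambda).
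\]
\end{lemma}

\begin{proof}
Let $K\in\cK^{10}$ be transported, of either parity. At $r=0$ the equation $DK=0$ reads $\partial_t\phi_K=\partial(2\phi_K''-6q\phi_K+12\phi_{\cH K})$. Together with \eqref{flux}, this gives
\[
\frac16\frac d{dt}\M[\phi_K\,\partial^{-1}G_z]=\M[qG_z]\,\M\phi_K-\M G_z\,\M[q\phi_K]-2\Cov(G_z,\phi_{(\cH-z)K}).
\]
By Lemma~\ref{l:selfav}, the time average of the left-hand side tends to zero. On the right we may replace $\cH$ by $H_x=\cH+\frac12\Box$. Indeed, $\M\phi_{\Box K}=0$, and $\int_0^t\M[\phi_{\Box K}G_z]\,ds=O(1)$ by Lemma~\ref{l:green}$(3)$ with $W=K$ and $\Lambda=R_z$. Therefore, uniformly for $\|K\|_{10}\le1$,
\begin{equation}\label{divcurl}
\frac1t\int_0^t\Big(2\Cov(G_z,\phi_{(H-z)K})+\rho(R_z)\M[q\phi_K]\Big)ds=\rho(pR_z)\,\M\phi_K+o(1).
\end{equation}

Let $t_n\to\infty$ and $\|\Lambda_n\|_1\le1$. It suffices to prove the claim along a subsequence. Let $\Pi$ be the spectral projection of $H$ onto $[1,E_0]$. Then $\|\Lambda_n-\Pi\Lambda_n\Pi\|_{3/4}\le CE_0^{-1/8}$. By \eqref{trace}, we may assume that $\Lambda_n=\Pi\Lambda_n\Pi$ for a fixed $E_0$.

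The value $\phi_{b(H)\Lambda_n}(x)$ is the inner product of $b(H)\Pi\delta_x$ and $\Lambda_n\delta_x$ in $L^2(\R)$. Hence it is the integral of $b$ against a measure of total variation at most $C\|\Lambda_n\delta_x\|$, and $\M|\phi_{b(H)\Lambda_n}|\le\|b\|_{L^2(\rho)}$. Also, the diagonal of $H^{-3/4}$ is bounded. So along a subsequence there are $\lambda,\iota\in L^2(\rho)$ and a signed measure $\Xi$ with $\iint E^{-3/4}d|\Xi|<\infty$, such that $\pi\Lambda_n\to\lambda$ weakly and, for all continuous $b$ and all $z<0$,
\begin{gather*}
\frac1{t_n}\int_0^{t_n}\M[q\phi_{b(H)\Lambda_n}]\,ds\to\rho(b\iota),\\
\frac1{t_n}\int_0^{t_n}\Cov(G_z,\phi_{b(H)\Lambda_n})\,ds\to\iint\frac{b(E')}{E-z}\,d\Xi(E,E').
\end{gather*}
With $K=b(H)\Lambda_n$, formula \eqref{divcurl} becomes
\begin{equation}\label{Xi}
2\iint\frac{(E'-z)b(E')}{E-z}\,d\Xi=\iint\frac{b(E')}{E-z}\big(p(E)\lambda(E')-\iota(E')\big)\,d\rho(E)\,d\rho(E').
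\end{equation}
Stieltjes inversion in $z$ gives $2(E'-E)\,\Xi=(p(E)\lambda(E')-\iota(E'))\,\rho\otimes\rho$. Since $\Xi$ is locally finite, for $\rho$-almost every $E'$ we obtain
\[
\lim_{\delta\to0}\int_{0<|E-E'|<\delta}\frac{|p(E)\lambda(E')-\iota(E')|}{|E-E'|}\,d\rho(E)=0 .
\]
Now $\rho$ has no atoms, and $\rho$-almost every $E'$ is a $\rho$-Lebesgue point of $p$ at which $\liminf_{\delta\to0}\delta^{-1}\rho([E'-\delta,E'+\delta])>0$. Hence $\iota=p\lambda$. Taking $b=R_z$ in \eqref{Xi} finishes the proof.
\end{proof}

The form just computed has null vectors when there is absolutely continuous spectrum. The next lemma shows that they are all excluded by a boundary condition on $\{L=0\}$.

\begin{lemma}\label{l:nondeg}
Let $\lambda\in L^2(E\rho)$ be real, with $\rho(\lambda)=0$. Assume that
\begin{itemize}
\item[(a)] $\cT_z(\lambda)=c\,\rho(R_z)$ for some constant $c$ and all $z<0$;
\item[(b)] $\re\rho(R_{E+i0}\lambda)=0$ for almost every $E$ with $L(E)=0$.
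\end{itemize}
Then $\lambda=0$.
\end{lemma}

\begin{proof}
Let $\mu$ be a limit point of $t^{-1}\int_0^t\mu^V_s\,ds$. It is translation invariant and has the same $\rho$ and $L$ as $V$. Write $\phi_b=\int b\,d\phi$, where $\phi$ is the spectral measure with $G_z=\int R_z\,d\phi$. By the Cauchy--Schwarz inequality, $\mu[\phi_b^2]\le C\rho(Eb^2)$. The functions $R_\zeta$, $\zeta<0$, span a dense subspace of $L^2(E\rho)$. Hence Lemma~\ref{l:twist} gives $\cT_z(b)=\Cov_\mu(G_z,\phi_b)$ for all $b\in L^2(E\rho)$. By (a), $\Cov_\mu(\phi_b,\phi_\lambda)=c\rho(b)$ for all such $b$. Taking $b=\lambda$ gives $\phi_\lambda=0$ almost surely, and so $\cT_z(\lambda)=0$.

Put $d(z)=\rho(R_z\lambda)/\rho(R_z)$. We must show that $d=0$. By \eqref{T}, $\rho(pR_z\lambda)=d(z)\rho(pR_z)$. Fix $z<0$ and let $b=R_z(\lambda-d(z))$, so that $\rho(b)=\rho(pb)=0$. By the resolvent identity, the pair $(\rho(R_\zeta b),\rho(pR_\zeta b))$ is $\frac{d(\zeta)-d(z)}{\zeta-z}$ times the pair $(\rho(R_\zeta),\rho(pR_\zeta))$. Thus $\cT_\zeta(b)=0$ for all $\zeta<0$, and as before $\phi_b=0$. By analytic continuation, for $\mu$-almost every $q$,
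\begin{equation}\label{dG}
\int R_z\lambda\,d\phi=d(z)\,G_z\qquad(\im z>0).
\end{equation}

We claim that $d(E+i0)$ is real almost everywhere. On $\{L=0\}$ it is a quotient of two purely imaginary numbers, by (b) and \eqref{kotani}. Decompose $\mu$ into components that are ergodic under translations. Their exponents $L^\alpha$ average to $L$. By the Ishii--Pastur theorem, $\phi$ almost surely has no absolutely continuous part on $\{L^\alpha>0\}$. Both Cauchy transforms in \eqref{dG} are then real almost everywhere on this set, and so is $d$. By Fubini's theorem, $d$ is real almost everywhere on $\{L>0\}$.

Next we use the classical bound for normalized Cauchy transforms \cite{CMR}:
\[
\int_\R\Big|\frac{\int R_{E+i\eta}\lambda\,d\phi}{G_{E+i\eta}+i}\Big|^2dE\le\pi\int\lambda^2\,d\phi\qquad(\eta>0).
\]
Put $\ell=(1+|z|)^{-1/2}$. In the variable $x/\ell$, the function $G_z/\ell$ solves a third order equation with bounded coefficients, and its Cauchy data are bounded away from zero. Both facts follow from \eqref{lenard}. So $|G_z|\ge c_0\ell$ on a fixed proportion of every interval of length $\ell$, and therefore $\mu[|G_z/(G_z+i)|^2]\ge c_1\ell^2$. Inserting \eqref{dG} and averaging over $\mu$, we obtain
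\[
\sup_{\eta>0}\int_\R\frac{|d(E+i\eta)|^2}{1+|E+i\eta|}\,dE<\infty .
\]
Thus $d$, transplanted to the unit disc, lies in the Hardy space $H^2$. It has real boundary values, so it is constant. The last bound forces the constant to be zero.
\end{proof}

We now let the data vary. Weak convergence refers to $L^2(\PP)$. To converge \emph{boundedly} means to converge for every $V\in\cD$, with a uniform bound.

\begin{prop}\label{p:main}
Let $t_n\to\infty$ and $z_1,z_2<0$. Let $g_n=\beta_{1,n}G_{z_1}(t_n)+\beta_{2,n}G_{z_2}(t_n)$, where the real functions $\beta_{i,n}$ depend measurably on $V$, $|\beta_{i,n}|_*\le C$, and $\|\beta_{i,n}\|_\infty/t_n\to0$ boundedly. Assume that for every trigonometric polynomial $h_0$,
\begin{equation}\label{hyp}
t_n^{-1}\M[g_n\,h'(t_n)]\to0\quad\text{weakly}.
\end{equation}
Then $\M[g_n\,G_\zeta'(t_n)]\to0$ weakly for every $\zeta<0$.
\end{prop}

\begin{proof}
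Let $\Lambda_n$ be the sum of the two kernels given by Corollary~\ref{c:formula}. Define an even $Z_n\in\cK^{-1}$ by
\[
\la K,Z_n\ra=\frac1{t_n}\int_0^{t_n}\M[\phi_K\phi_{\Lambda_n}]\,ds\qquad(K\in\cK^1\text{ even and transported}).
\]
By \eqref{trace}, both sequences are bounded. Pass to a subsequence along which $\Lambda_n\to\Lambda$ weakly in $L^2(\PP;\cK^1)$ and $Z_n\to Z$ weakly in $L^2(\PP;\cK^{-1})$. By \eqref{pair}, it suffices to show that $\lambda=\pi\Lambda$ vanishes for almost every $V$. We have $\rho(\lambda)=\M\phi_\Lambda=0$, and we verify the other hypotheses of Lemma~\ref{l:nondeg}.

We first show that $Z$ is a multiple of $\mathrm{Id}$. For smooth odd $K$, Lemma~\ref{l:green}$(3)$ gives $\la\Box K,Z_n\ra=O(1/t_n)$. Hence $\Box Z=0$. Put $Y=\cH^{-1}Z\in\cK^1$, and transport it. By Lemmas~\ref{l:green}$(2)$ and \ref{l:W}, for every smooth $h_0$ and every time $s$,
\begin{equation}\label{ZY}
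\la\Gamma_h,Z\ra=-\tfrac12\M[\phi_Y(s)\,\cL_0h(s)].
\end{equation}
By \eqref{key} and \eqref{hyp}, for almost every $V$ the left-hand side vanishes whenever $h_0$ is $\cos m\theta$ or $\sin m\theta$. The right-hand side at $s=0$ is linear and continuous in $h_0$, so both sides vanish for all $h_0$. As $h(s)$ is then an arbitrary smooth function, $\cL_0\phi_Y(s)=0$. Along almost every line, $\phi_Y(s)$ is therefore a combination of $\psi_+^2$, $G_0$ and $\psi_-^2$. Since $\phi_Y(s)\in L^2(\T)$, the exponentially growing terms are absent. By ergodicity, $\phi_Y(s)=cG_0(s)$. The constant $c=\M\phi_Y/\M G_0$ does not depend on $s$.

Put $N=Y-cR_0\in L^2(\PP;\cK^1)$. Its diagonal vanishes at all times. So $\la N,Z_n\ra=0$ for every $n$, and $\la N,\mathrm{Id}\ra=0$. Since $\cH N=Z-c\,\mathrm{Id}$, we conclude that $\int\la N,\cH N\ra\,d\PP=0$. Thus $Z=c\,\mathrm{Id}$, with $c$ depending on $V$.

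By Lemma~\ref{l:twist}, $\la R_z,Z_n\ra-\cT_z(\pi\Lambda_n)\to0$ boundedly. Hence $\cT_z(\lambda)=\la R_z,Z\ra=\frac c2\rho(R_z)$, which is (a).

Finally, let $\zeta=E+i\eta$ with $E\ge1$, $\eta>0$. By the second identity in \eqref{pair},
\[
|\re\la R_\zeta,\Lambda_n\ra|\le C\,\M\big[|\re G_\zeta(t_n)|+\eta\im G_\zeta(t_n)\big].
\]
By \eqref{kotani}, this is at most $C(\partial_\eta L)^{1/2}(L/\eta-\partial_\eta L)^{1/2}+C\eta\,\partial_\eta L$. This bound does not depend on $n$, so it also holds for $\Lambda$. Letting $\eta\to0$ gives (b).
\end{proof}

\subsection{Invariant measures}
From now on, \emph{invariant} and \emph{ergodic} refer to the abelian group of homeomorphisms of $\cX$ generated by the translations and the flows $X_\zeta$. Let $\mu$ be an invariant probability measure, and put
\[
\mathsf K(\zeta,z)=\mu[X_\zeta\Psi_z]=\mu[G_\zeta f_z]/(\zeta-z).
\]
Let $\mathcal R$ be the complex span of the functions $R_\zeta$, $\zeta<0$. For $b\in\mathcal R$, the function $y\mapsto|y|\,b(H)(0,y)$ is bounded in $H^1(\R)$ and vanishes at $y=0$. Hence the formula
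\begin{equation}\label{tau}
\int a\,d\tau_b=\mu\Big[\int|y|\,a(H)(0,y)\,b(H)(0,y)\,dy\Big]
\end{equation}
defines a measure $\tau_b$ of total mass zero, with a density in $L^2(E\rho)$. We call this density $v_\zeta$ when $b=R_\zeta$. By translation invariance, $\rho(R_zv_\zeta)=2\mu[J(z,\zeta)]$. By invariance and \eqref{flux}, $\partial_z\mathsf K=-2\mu[X_\zeta\cW]=\rho(R_zv_\zeta)+(\zeta-z)^{-2}$. Since $\mathsf K\to0$ as $z\to-\infty$, formula \eqref{K} holds for every invariant $\mu$.

For measures $\gamma=v\rho$ of total mass zero with $v\in L^2(E\rho)$, put
\[
I(\gamma)=\iint\log\frac1{|E-E'|}\,d\gamma(E)\,d\bar\gamma(E'),\qquad\cE(\gamma)=\rho(L|v|^2)+I(\gamma).
\]
These Hermitian forms are finite by \eqref{logb}, and the logarithmic energy $I$ is positive definite. In particular, \eqref{ndr} has at most one solution in this class. If the functions $v_\zeta$ solve \eqref{ndr}, then for $b\in\mathcal R$,
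\begin{equation}\label{dual}
\cE(\gamma,\tau_b)=\int\bar b\,d\gamma,\qquad Q(b):=\int\bar b\,d\tau_b=\cE(\tau_b).
\end{equation}

\begin{lemma}\label{l:ergodic}
Let $\mu$ be ergodic. Then $\mu$ has all the properties in part $(1)$ of Theorem~B, so it is determined by $\rho$. Moreover, for distinct $\zeta,z,z'<0$,
\begin{equation}\label{two}
\mu[f_{z'}X_\zeta\Psi_z-f_zX_\zeta\Psi_{z'}]=\mu[f_{z'}]\,\mathsf K(\zeta,z)-\mu[f_z]\,\mathsf K(\zeta,z').
\end{equation}
\end{lemma}

\begin{proof}
Along each one-parameter subgroup, the linear growth rate of $\Psi_z$ exists almost surely. The flows commute and $\Psi_z$ has bounded derivatives, so this rate is invariant under the whole group. It is therefore constant. Thus Lemma~\ref{l:rate} applies to the $X_\zeta$-orbit of a typical point, with $u=\frac12\re\mathsf K(\zeta,\cdot)$. In view of \eqref{K}, its conclusion $Lv=u$ is \eqref{ndr}.

Choose $n$ of the generating flows, with times $s\in\R^n$. Choose $\Theta_1,\dots,\Theta_n$ among the functions $\Psi_z$ and $\log G_z$, $z<0$. The maps $s\mapsto(\Theta(Ns)-\Theta(0))/N$ are uniformly Lipschitz. By the previous paragraph, as $N\to\infty$ they converge almost surely to the linear map with matrix $\mu[\nabla\Theta]$, first for rational $s$ and hence locally uniformly. Jacobians are weakly continuous under such convergence. Integrating over the unit cube and over $\mu$, we obtain
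\begin{equation}\label{jac}
\mu[\det\nabla\Theta]=\det\mu[\nabla\Theta].
\end{equation}
For the translations and $X_\zeta$, this is \eqref{two}. For $X_{\zeta_1},\dots,X_{\zeta_n}$ and $\Theta_j=\Psi_{z_j}$, it is \eqref{det}. Since $2\sqrt{-\zeta}\,G_\zeta\to1$ as $\zeta\to-\infty$, formula \eqref{det} determines all joint moments of the bounded variables $f_z$. So it determines the law of $G$.

Write $\sigma_--\sigma_+=\ve\sigma$, where $|\ve|\le1$. Since $G_z'/G_z=m_--m_+$, formulas \eqref{sigma} and \eqref{lax} give
\[
X_\zeta\log G_z=G_\zeta\int\frac{\ve(E)\,d\sigma(E)}{(E-z)(E-\zeta)} .
\]
Let $1\le m\le n$. In \eqref{jac} take $\Theta_j=\log G_{z_j}$ for $j\le m$, and $\Theta_j=\Psi_{z_j}$ for $j>m$. The right-hand side vanishes. With $E_j=z_j$ for $j>m$, we get
\[
\mu\Big[\prod_{i\le n}G_{\zeta_i}\prod_{j>m}f_{z_j}\int\det\Big(\frac1{\zeta_i-E_j}\Big)\prod_{j\le m}\frac{\ve(E_j)\,d\sigma(E_j)}{E_j-z_j}\Big]=0 .
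\]
Invert the Stieltjes transforms in $z_1,\dots,z_m$. The Cauchy determinant is non-zero when $E_1,\dots,E_m$ are distinct, so we may divide by it there. Then let all $\zeta_i\to-\infty$. The remaining factor $\prod_{j>m}f_{z_j}$ is an arbitrary monomial. Hence the conditional expectation of the measure $(\ve\sigma)^{\otimes m}$, given $G$, vanishes off the diagonals.

For $m=2$ this shows that $\ve=0$ on the continuous part of $\sigma$. A common atom of $\sigma_+$ and $\sigma_-$ gives an eigenfunction of $H$ that vanishes at $0$. For each $q$, only countably many points are zeros of eigenfunctions. By translation invariance, common atoms therefore have probability zero. So $\ve=\pm1$ on the atoms of $\sigma$. Every non-empty product of distinct signs has conditional mean zero, which means that the signs are independent and fair.
\end{proof}

It remains to rule out a limit state that is a mixture of ergodic measures with different densities of states. We need an approximation lemma.

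\begin{lemma}\label{l:approx}
Let $\mu$ be invariant, and assume that its functions $v_\zeta$ solve \eqref{ndr}. For every complex $\vp\in C_c^\infty(\R)$ there are $b_n\in\mathcal R$ such that $|b_n|\le C/E$ and $b_n\to L\vp$ pointwise on $[1,\infty)$, and $\limsup Q(b_n)\le\rho(L|\vp|^2)$.
\end{lemma}

\begin{proof}
Recall that $|\int b\,d\gamma|\le C\|\nabla b\|_{L^2(\C)}I(\gamma)^{1/2}$ for $b\in C_c^1(\C)$ and $\gamma$ of total mass zero. Extend $\vp$ to a function in $C_c^\infty(\C)$. Since $L$ is subharmonic and locally bounded, $L\vp\in H^1(\C)$, and its mollifications converge to it both in $H^1$ and pointwise. On $[1,\infty)$, each mollification is a smooth function of $1/E\in[0,1]$ that vanishes at $0$. It can be approximated in $C^1[0,1]$ by elements of $\mathcal R$, because the closure of $\mathcal R$ contains $E^{-j}$ for all $j\ge1$. The energy $I(\gamma)$ is invariant under $E\mapsto1/E$. So we can find $b_n\in\mathcal R$ with the stated pointwise properties and with $|\int(b_n-L\vp)\,d\gamma|\le\delta_nI(\gamma)^{1/2}$ for all $\gamma$, where $\delta_n\to0$. By \eqref{dual} and the Cauchy--Schwarz inequality,
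\[
Q(b_n)\le\Big|\int L\bar\vp\,d\tau_{b_n}\Big|+\delta_nI(\tau_{b_n})^{1/2}\le\big(\rho(L|\vp|^2)^{1/2}+\delta_n\big)\,Q(b_n)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:rigid}
An invariant probability measure that satisfies \eqref{two} is ergodic.
\end{lemma}

\begin{proof}
Write $\mu=\EE\mu^\alpha$ with $\mu^\alpha$ ergodic. The quantities $L,\rho,\mathsf K,\tau_b,Q$ are the averages of those of the components. Fix $\zeta<0$ and put $u=-\re\mathsf K(\zeta,\cdot)$, so that \eqref{ndr} reads $Lv_\zeta=u$. Identity \eqref{two} holds for $\mu$ and for every $\mu^\alpha$. Continue it analytically, and symmetrize it under $z\mapsto\bar z$ and under $z'\mapsto\bar z'$. This gives
\[
\EE[L^\alpha(z')u^\alpha(z)-L^\alpha(z)u^\alpha(z')]=L(z')u(z)-L(z)u(z').
\]
Applying $\Delta$ in $z$, we get an identity of measures on $[1,\infty)$:
\[
\EE\big[(L^\alpha(z')v^\alpha_\zeta(E)-u^\alpha(z'))\,d\rho^\alpha(E)\big]=(L(z')v_\zeta(E)-u(z'))\,d\rho(E).
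\]
It holds for every non-real $z'$, and by continuity we may substitute $z'=E+i\eta$. Let $\eta\to0$. The bounds in Lemma~\ref{l:rate} and \eqref{logb} justify dominated convergence. The left-hand side tends to zero by Lemma~\ref{l:ergodic}. Thus $\mu$ itself satisfies \eqref{ndr}.

Fix $0\le\vp\in C_c^\infty(\R)$. For $k\in\R$ put $\gamma_k^\alpha=(e^{ikE}-c_k^\alpha)\vp\rho^\alpha$, where $|c_k^\alpha|\le1$ is chosen to make the total mass zero. By \eqref{logb} and dominated convergence, the averages of $|c^\alpha_k|^2$ and $I(\gamma^\alpha_k)$ over $0\le k\le k_0$ tend to zero as $k_0\to\infty$, with bounds uniform in $\alpha$. Choose a sequence of values of $k$ along which $\EE[|c^\alpha_k|^2+I(\gamma_k^\alpha)]\to0$. By \eqref{dual} for the components, every $b\in\mathcal R$ satisfies
\[
\Big|\EE\int\bar b\,d\gamma_k^\alpha\Big|^2\le\EE[Q^\alpha(b)]\;\EE[\cE^\alpha(\gamma_k^\alpha)]=Q(b)\;\EE[\cE^\alpha(\gamma_k^\alpha)].
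\]
Insert the functions $b_n$ given by Lemma~\ref{l:approx} for $\mu$ and $e^{ikE}\vp$. Let $n\to\infty$, and then pass to the limit in $k$. The result is $\rho(L\vp^2)^2\le\rho(L\vp^2)\,\EE[\rho^\alpha(L^\alpha\vp^2)]$. Hence $L\rho\le\EE[L^\alpha\rho^\alpha]$ as measures, and so
\[
\Delta\,\EE[(L^\alpha-L)^2]\ge4\pi\,\EE[(L^\alpha-L)(\rho^\alpha-\rho)]=4\pi\big(\EE[L^\alpha\rho^\alpha]-L\rho\big)\ge0 .
\]
By \eqref{exp} and (P2), $L^\alpha=L$ for almost every $\alpha$. By Lemma~\ref{l:ergodic}, almost all the components coincide.
\end{proof}

\section{Proof of the Main Results}\label{sec3}

The assumption on $\PP$ enters only through the following observation. Let $h_0$ be $\cos m\theta$ or $\sin m\theta$, and let $d_h$ denote differentiation with respect to $V$ in the direction $h_0'$.

\begin{lemma}\label{l:ibp}
Let $\PP$ be diffuse. If $B_n\to0$ boundedly on $\cD$ and the functions $d_hB_n$ are uniformly bounded, then $d_hB_n\to0$ weakly.
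\end{lemma}

\begin{proof}
We may assume $m\ne0$. Fix all coefficients except $c(\pm m)$. Integration by parts shows that $d_hB_n\to0$ against smooth functions with compact support in the open disc of $c(m)$. By boundedness, the same holds against every integrable function on the disc. Now integrate over the remaining coefficients.
\end{proof}

\begin{proof}[Proof of Theorem A]
$(1)$ Let $t_n\to\infty$. Since $\cX$ is compact, after passing to a subsequence there is a measurable family of probability measures $\mu^V$ on $\cX$ such that $\mu^V_{t_n}[F]\to\mu^V[F]$ weakly for all $F\in C(\cX)$. For almost every $V$, the measure $\mu^V$ is translation invariant and has the same density of states as $V$. We show that it is invariant and satisfies \eqref{two}. By Lemmas~\ref{l:rigid} and \ref{l:ergodic}, it is then the unique ergodic measure with this density of states. So it does not depend on the subsequence, and $(1)$ follows with $\mu_\infty^V=\mu^V$.

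Let $A$ be a smooth functional defined near $\cQ$, with gradient $\nabla A$ in $L^2(\T)$. Then
\begin{equation}\label{chain}
d_h\big(A(q(t))\big)=\M[\nabla A\,h'(t)],\qquad X_\zeta A=2\M[\nabla A\,G_\zeta'] .
\end{equation}
Suppose that $A(q(t_n))/t_n\to0$ boundedly, and that $g_n=\nabla A(q(t_n))$ has the form required in Proposition~\ref{p:main}. By \eqref{key}, the derivatives of $B_n=A(q(t_n))/t_n$ are uniformly bounded in each direction $h_0'$. So Lemma~\ref{l:ibp} gives \eqref{hyp}, and the proposition yields
\begin{equation}\label{XA}
(X_\zeta A)(q(t_n))\to0\quad\text{weakly}.
\end{equation}
We apply this to two kinds of functionals.

First let $F$ be a real polynomial in finitely many values $q(x_j)$. Such functions are dense in $C(\cX)$. Put $A_s=\M[F\circ e^{sX_\zeta}]$. Every $\partial$-derivative of $\nabla A_0$ is bounded on $\cQ$. The transpose of the linearization of $X_\zeta$ is $g\mapsto-2\int\partial_x(R_\zeta(x,\cdot)^2)\,g(x)\,dx$, which is bounded on each space $C^k_b(\R)$. So the same bounds hold for $\nabla A_s$, locally uniformly in $s$. Thus $\nabla A_s=\beta G_{-1}$, where $\beta$ and its derivatives are bounded, and \eqref{XA} applies. Since $X_\zeta A_s=\partial_sA_s$, integration in $s$ gives $\mu^V[F\circ e^{sX_\zeta}]=\mu^V[F]$ almost surely. By continuity, countably many choices of $F,s,\zeta$ suffice. Hence $\mu^V$ is invariant for almost every $V$.

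Next take the non-local functional $A=\M[f_{z'}\,\partial^{-1}f_z]$, with $z,z'<0$. By Lemma~\ref{l:selfav}, $A(q(t))/t\to0$ boundedly. Its variation is $\M[\delta f_{z'}\,\partial^{-1}f_z]-\M[\delta f_z\,\partial^{-1}f_{z'}]$. We have
\[
\delta f_z(x)=f_z(x)^2\int R_z(x,y)^2\,\delta q(y)\,dy,\qquad R_z(x,y)^2=G_z(x)G_z(y)e^{-|\Psi_z(x)-\Psi_z(y)|}.
\]
Consequently $\M[w\,\delta f_z]=\M[\beta G_z\,\delta q]$, where
\[
\beta(y)=\int e^{-|\Psi_z(x)-\Psi_z(y)|}\,w(x)\,d\Psi_z(x).
\]
This is a convolution in the variable $\Psi_z$, so $\|\beta\|_\infty\le2\|w\|_\infty$ and $|\beta|_*\le C|w|_*$. Take $w=\partial^{-1}f_{z'}$, and argue in the same way with $z,z'$ interchanged. By Lemma~\ref{l:selfav}, $\nabla A$ has the required form. By \eqref{lax},
\[
X_\zeta A=\M\big[(f_{z'}-\M f_{z'})X_\zeta\Psi_z-(f_z-\M f_z)X_\zeta\Psi_{z'}\big].
\]
The means $\M f_z$ and $\M f_{z'}$ are conserved. Therefore \eqref{XA} says that $\mu^V$ satisfies \eqref{two} almost surely. This proves $(1)$.

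$(2)$ It suffices to treat polynomials $F$ as above. Put $Y_t=\mu^V_t[F]-\mu_\infty^V[F]$. We claim that
\begin{equation}\label{orth}
\int Y_{t_n}Y_{t_n'}\,d\PP\to0\qquad\text{if }t_n'\ge1\text{ and }t_n/t_n'\to\infty .
\end{equation}
Given this, $(2)$ follows by expanding the square of the logarithmic average.

Put $\chi_n=\mu^V_{t_n'}[F]$. By \eqref{key}, $d_h\chi_n=O(t_n')=o(t_n)$. Hence Lemma~\ref{l:ibp}, applied to $B_n=\chi_nA_s(q(t_n))/t_n$, gives \eqref{hyp} for $g_n=\chi_n\nabla A_s(q(t_n))$. As in part $(1)$, every weak limit of the signed measures $\chi_n\mu^V_{t_n}$ is invariant. It is dominated by $C\mu_\infty^V$, and $\mu_\infty^V$ is ergodic. So it equals $\chi\mu_\infty^V$, where $\chi$ is the weak limit of $\chi_n$ along the same subsequence. Therefore $\int\chi_nY_{t_n}\,d\PP\to0$. By $(1)$, also $\int\mu^V_\infty[F]\,Y_{t_n}\,d\PP\to0$. This proves \eqref{orth}. The last assertion of the theorem follows by a diagonal argument.
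\end{proof}

\begin{proof}[Proof of Theorem B]
Part $(1)$ is Lemma~\ref{l:ergodic}. For part $(2)$, let $0\le\vp\in C_c^\infty(\R)$, and apply Lemma~\ref{l:approx} to $e^{ikE}\vp$. The functions $b_n$ converge in $L^2(\rho)$, so \eqref{tau} and Fatou's lemma give
\[
\mu\Big[\int|y|\,\big|\big(e^{ikH}(L\vp)(H)\delta_0\big)(y)\big|^2dy\Big]\le\rho(L\vp^2)\qquad\text{for all }k\in\R .
\]
If the vector $(L\vp)(H)\delta_0$ has a component in the continuous subspace of $H$, then by the RAGE theorem the Ces\`aro means in $k$ of the inner integral tend to infinity. So this has probability zero. By translation invariance, almost surely $(L\vp)(H)\delta_x$ lies in the pure point subspace for almost every $x$. Since $\vp$ is arbitrary, the spectral measure is pure point on $\{L>0\}$.

Now let $\rho(L\vp^2)>0$, and suppose that $S$ is pure point. Put $b_k=e^{ikE}\vp$, and let $S_k$ be the power spectrum of the stationary process $\phi_{b_k}(x)$. The derivatives of this process are bounded uniformly in $k$. Let $(E_j,\psi_j)$ be the eigenvalues and normalized eigenfunctions of $H$. By Wiener's theorem and the previous paragraph,
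\begin{equation}\label{wiener}
\lim_{k_0\to\infty}\frac1{k_0}\int_0^{k_0}\!\!\int\xi^2\,dS_k(\xi)\,dk=\mu\Big[\sum_j\vp(E_j)^2\,\big|(\psi_j^2)'(0)\big|^2\Big]>0 .
\end{equation}

On the other hand, \eqref{flux} gives $X_\zeta G_z=-\partial_xJ=-\int\sgn(y)R_z(0,y)R_\zeta(0,y)\,dy$ at $x=0$. Invariance gives $\mu[X_\zeta(G_z(0)\,q(x))]=0$. By bilinearity, for $b\in\mathcal R$,
\[
2\,\partial_x\,\mu\big[\phi_b(0)\overline{\phi_b(x)}\big]=\mu\Big[q(x)\int\sgn(y)\,|b(H)(0,y)|^2\,dy\Big].
\]
By approximation in the norm $\sup_EE|b(E)|$, this also holds for $b=b_k$. The inner integral is then bounded uniformly in $k$. Taking Fourier transforms in $x$ and using the Cauchy--Schwarz inequality, we find $\int_U|\xi|\,dS_k\le CS(U)^{1/2}$ for every Borel set $U$. As $\int|\xi|^3dS_k\le C$, it follows that $\int_U\xi^2\,dS_k\le CS(U)^{1/4}$. Since $S$ is pure point, we can make this arbitrarily small by taking $U$ to be the complement of a finite set.

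It remains to consider a single frequency $\xi$. Let $P_\xi$ be the projection in $L^2(\mu)$ onto the corresponding eigenspace of the translations. By the first paragraph of the proof of Lemma~\ref{l:ergodic}, almost every $q$ has density of states $\rho$. Hence $|P_\xi\phi_b|\le P_0\phi_{|b|}=\rho(|b|)$. So $S_k(\{\xi\})=\|P_\xi\phi_{b_k}\|^2$ is the integral of $b_k(E)\overline{b_k(E')}$ against a fixed measure dominated by $\rho\otimes\rho$. Its Ces\`aro means tend to zero, because $\rho$ has no atoms. Thus the limit in \eqref{wiener} is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $\delta>0$ be the mass of the continuous part of $S$. The power spectrum of $\mu^V_t$ is $\sum_n|c(t,n)|^2\delta_{n\omega}$. By Theorem~A$(2)$, for almost every $V$ its logarithmic averages converge weakly to $S$ along the sequence $T_j$. The complement of $\{n\omega:|n|\le N\}$ is open and has $S$-measure at least $\delta$. This gives the inequality. Hence the orbit is not precompact in $L^2(\T)$, and so it is not precompact in $L^\infty(\R)$.
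\end{proof}

\end{document}
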